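\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{problem}{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathscr}
\newcommand{\Eq}{\mathsf E}
\newcommand{\Cl}{\mathsf C}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[Infinitely many minimal hyperspheres]{Existence of infinitely many minimal hyperspheres in $\mb S^n$ for every $n\geq 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

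\begin{document}

\begin{abstract}
We prove that for every $n\geq4$ the round sphere $\mb S^n$ contains infinitely many pairwise non-congruent embedded minimal hyperspheres. In particular, we obtain a solution of Chern's spherical Bernstein problem which works in all these dimensions at once and needs no computer assistance. The hyperspheres are isotopic to the equator, have bounded volume and unbounded Morse index, and converge to the union of an equator and a Clifford hypersurface. The proof desingularizes this union with a helicoidal version of Scherk's tower.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

S.~S.~Chern raised the following question in 1969, and returned to it at the International Congress of 1970.

\begin{problem}[The spherical Bernstein problem \cite{Ch69,Ch70}]
Must an embedded minimal hypersurface of the round sphere $\mb S^n$ which is diffeomorphic to $S^{n-1}$ be an equator?
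\end{problem}

We call such a hypersurface an embedded minimal hypersphere. For $n=3$ the answer is yes, by Almgren \cite{Alm66} and Calabi \cite{Cal67}. We show that in each higher dimension there are infinitely many counterexamples. The proof is completed in Section \ref{sec:proof}.

\begin{thmx}\label{thm:A}
For every $n\geq 4$, the round sphere $\mb S^n$ contains infinitely many pairwise non-congruent embedded minimal hyperspheres.
\end{thmx}

In dimension three there is a well developed theory for counting minimal spheres. Yau \cite[Problem 89]{Yau82} asked for four embedded minimal spheres in every Riemannian $S^3$. After the work of Simon--Smith \cite{Sm82}, White \cite{Wh91} and Haslhofer--Ketover \cite{HK19}, Z.~Wang and Zhou \cite{WZ23} found four when the metric is bumpy or has positive Ricci curvature. Later they found two for an arbitrary metric \cite{WZ26}. When the Ricci curvature is positive, the embedded minimal spheres form a compact set by Choi--Schoen \cite{CS85}.

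In higher dimensions the count has been open even for the round metric. Hsiang \cite{Hs83a,Hs83b} constructed infinitely many embedded minimal hyperspheres for
\[ n\in\{4,5,6,7,8,10,12,14\}. \]
His examples come from an ordinary differential equation whose solutions oscillate around an unstable minimal cone; see also Carlotto--Schulz \cite{CaS23}. The oscillation is a low-dimensional phenomenon. For instance, Cheng--Lai--Wei \cite{CLW26} proved that for $p\geq4$ an $O(p)\times O(p)$-equivariant embedded minimal hypersphere of $\mb S^{2p}$ is an equator. Hsiang--Sterling \cite{HS86} found further examples, and Tomter \cite{To87} found a non-equatorial one in every even dimension. T.~Wang, Z.~Wang and Zhou \cite{WWZ26} gave a min-max construction in $\mb S^4$. Very recently Qin, T.~Wang and Zhou \cite{QWZ26} reported a computer-assisted construction of a non-equatorial example for every odd $n\geq9$, which completed the answer to Chern's question. As far as we know, infinitely many examples were available only in Hsiang's eight dimensions. Our proof uses none of these results.

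Theorem \ref{thm:A} follows from a desingularization theorem. Write the points of $\mb S^n$ as $(z_1,z_2,v,y)\in\mb C\times\mb C\times\mb R^{n-4}\times\mb R$, and consider the equator and the minimal Clifford hypersurface
\[ \Eq=\{y=0\},\qquad \Cl=\Big\{|z_1|^2=\frac1{n-1}\Big\}\cong S^1\times S^{n-2}. \]
They meet orthogonally along a copy of $S^1\times S^{n-3}$.

\begin{thmx}\label{thm:B}
Let $n\geq4$. For every sufficiently large integer $\ell$ there is a smooth closed embedded minimal hypersurface $M_\ell\subset\mb S^n$ with the following properties.
\begin{enumerate}
\item $M_\ell$ is smoothly isotopic to the equator. In particular it is diffeomorphic to the standard $S^{n-1}$.
\item $M_\ell$ is invariant under the circle action $(z_1,z_2)\mapsto(e^{it}z_1,e^{i\ell t}z_2)$, and under $O(n-4)$ acting on $v$.
\item As $\ell\to\infty$, $M_\ell$ converges to $\Eq\cup\Cl$ as a varifold with multiplicity one, and smoothly away from $\Eq\cap\Cl$.
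\item The Morse index of $M_\ell$ is at least $c(n)\ell^{n-2}$, where $c(n)>0$.
\end{enumerate}
\end{thmx}

\begin{remark}
Thus the Choi--Schoen theorem fails for hyperspheres in every dimension $n\geq4$, even under a volume bound. The limits of Hsiang's sequences have two singular points, whereas our limit is singular along a set of codimension one in the hypersurface. Taking cones, we also obtain in each $\mb R^{n+1}$, $n\geq4$, infinitely many non-congruent minimal hypercones of bounded density, each of which has an isolated singularity and is mapped to a hyperplane by a homeomorphism of $\mb R^{n+1}$.
\end{remark}

The use of Scherk towers to desingularize intersecting minimal surfaces goes back to Kapouleas \cite{Kap97} and Traizet \cite{Tr96}; see \cite{KW22} for $\mb S^3$. Nguyen \cite{Ng14}, Kapouleas--Kleene--M\o ller \cite{KKM18} and Kapouleas--Li \cite{KL21} treated a plane crossing a rotational surface orthogonally, with a symmetry that exchanges the two sides of the tower. We use the same kind of symmetry. Our model is obtained by solving a problem of Jenkins--Serrin type \cite{JS66} and reflecting, as in Lawson \cite{La70}. Other higher-dimensional analogues of Scherk's surface are due to Pacard \cite{Pa02}, and circle-invariant minimal hypersurfaces of $\mb S^4$ are studied in \cite{WWZ26,Wa26}. The new point here is a tower which leaves the topology of the equator unchanged.

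\subsection{Sketch of the proof}
A Scherk tower divides the intersection of two hypersurfaces into thin stripes, and joins the four adjacent regions in opposite pairs through alternate stripes. Parallel stripes create many handles. We use instead the two sides of the helicoid $\{\re(z_1^\ell\bar z_2)=0\}$ in $\Eq\cap\Cl$. They are thin when $\ell$ is large, but each of them is homotopy equivalent to a circle. The resulting hypersurface has the shape of
\[ y\Big(\frac1{n-1}-|z_1|^2\Big)=\varepsilon\re(z_1^\ell\bar z_2). \]
For fixed $z_1$ this is a nontrivial linear equation in $(z_2,v,y)$. So it describes a family of great spheres parametrized by a disk, and such a family can be untwisted to the equator. The construction needs the second complex coordinate $z_2$, and hence $n\geq4$.

There are three analytic points.
\begin{itemize}
\item Along the axis of the helicoid the classical Scherk surface is not a good model. We construct a model in $\mb R^2\times(\Eq\cap\Cl)$ as a limit of minimal graphs, with estimates independent of $\ell$ after rescaling by $\ell$.
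\item The instability of the tower would produce many small eigenvalues. A symmetry exchanging the two sides removes them. In the symmetric class, the translation normal to $\Cl$ gives a Jacobi field which is positive on half of the model, and this yields a coercivity estimate.
\item The tower has to move by an amount which is not small compared with its own size. We treat this displacement as a separate unknown function on $\Cl$, with a norm that measures only its slope and its size relative to the sphere. The linearized operator then has a right inverse bounded by a power of $\log\ell$. The initial error is $\ell^{-1}$ times such a power, so the contraction principle applies.
\end{itemize}

\subsection{Outline of the paper}
Section \ref{sec:prelim} fixes the coordinates and symmetries. The model is built in Section \ref{sec:model}. In Section \ref{sec:initial} we define the approximate solution and determine its isotopy class. Section \ref{sec:linear} contains the linear theory, and Section \ref{sec:proof} the proofs of Theorems \ref{thm:A} and \ref{thm:B}.

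\section{Preliminaries}\label{sec:prelim}

\subsection*{Notations}
\begin{itemize}
\item The dimension $n\geq4$ is fixed, and $\ell$ is a large integer. The constants $c,C,C_k$ are positive and never depend on $\ell$.
\item $a=(n-1)^{-1/2}$, $b=\sqrt{1-a^2}$ and $\theta_0=\arccos a$.
\item $\psi:\mb R\to[0,1]$ is a smooth even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.
\item A hypersurface with unit normal $\nu$ has mean curvature $H=\dv\nu$ and Jacobi operator $L=\Delta+|A|^2+\Ric(\nu,\nu)$. Under a variation with velocity $f\nu+Z$, where $Z$ is tangential, the derivative of $H$ is $-Lf+Z(H)$.
\item $B_t(p)$ is the intrinsic ball of radius $t$ in the manifold under discussion.
\end{itemize}

\subsection{Coordinates}
Write
\[ z_1=\cos\theta\,e^{i\alpha},\qquad (z_2,v,y)=\sin\theta\,\omega,\qquad \omega=(\cos s\,\omega',\sin s)\in S^{n-2}, \]
where $\theta\in[0,\frac\pi2]$, $|s|\leq\frac\pi2$ and $\omega'\in S^{n-3}\subset\mb C\times\mb R^{n-4}$. Let $w\in\mb C$ be the first component of $\omega'$. From now on $\mb S^n$ carries the metric $g=\ell^2g_{\rm round}$. Put
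\[ X=\ell(\theta-\theta_0),\qquad Y=\ell bs,\qquad x=(\alpha,\omega')\in N:=S^1\times S^{n-3}. \]
Then $\Cl=\{X=0\}$, $\Eq=\{Y=0\}$, and
\begin{equation}\label{eq:g}
g=dX^2+\ell^2\cos^2\theta\,d\alpha^2+\frac{\sin^2\theta}{b^2}\big(dY^2+\ell^2b^2\cos^2s\,g_{S^{n-3}}\big).
\end{equation}
We compare $g$ with the product metric
\[ g_0=dX^2+dY^2+g_N,\qquad g_N=\ell^2a^2d\alpha^2+\ell^2b^2g_{S^{n-3}}, \]
on $\mb R^2\times N$. Set
\[ d=\max\{|X|,|Y|\},\qquad \varrho=1+d,\qquad \psi_t=\psi(X/t)\psi(Y/t). \]
By \eqref{eq:g}, $g-g_0$ is a combination of $g_0$-parallel tensors whose coefficients are smooth functions of $(X/\ell,Y/\ell)$ vanishing at the origin. Hence, for $1\leq t\leq c\ell$, the following hold on $\{d\leq t\}$ in every $C^k$ norm:
\begin{equation}\label{eq:metric}
g-g_0=O(t/\ell),\qquad \nabla(g-g_0)=O(1/\ell),\qquad \partial_Xg=\ell^{-1}k_1+O(t/\ell^2).
\end{equation}
Here $k_1$ is the bounded $g_0$-parallel tensor which equals $\ell\partial_Xg$ along $\{X=Y=0\}$.

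\subsection{Symmetries and the helicoid}
Let $G_+$ be the group generated by $O(n-4)$ and the maps
\[ \rho_t(z_1,z_2,v,y)=(e^{it}z_1,e^{i\ell t}z_2,v,y),\qquad \tau(z_1,z_2,v,y)=(\bar z_1,\bar z_2,v,y). \]
Let $\sigma(z_1,z_2,v,y)=(z_1,-z_2,v,-y)$ and $G=G_+\times\{1,\sigma\}$. Let $\chi:G\to\{\pm1\}$ be the character with kernel $G_+$. We call a function \emph{even} if it is $G$-invariant, and \emph{odd} if $f\circ\gamma=\chi(\gamma)f$ for all $\gamma\in G$.

The group $G$ also acts isometrically on $(\mb R^2\times N,g_0)$. If $\bar x$ is obtained from $x$ by changing $w$ to $-w$, then $\sigma(X,Y,x)=(X,-Y,\bar x)$. The product has the further isometry
\[ \sigma'(X,Y,x)=(-X,Y,\bar x), \]
which is not an isometry of $g$. The functions $Y$ and
\[ h(x)=\re(e^{i\ell\alpha}\bar w) \]
are odd. We define
\[ \mc H=\{h=0\}\subset N,\qquad \Gamma=\{Y=0,\ h=0\}\subset\mb R^2\times N. \]

Let $D_\alpha$ be the unit vector field along the $\alpha$-circles of $N$. A function is \emph{antiperiodic} if it changes sign under $\alpha\mapsto\alpha+\pi/\ell$, which is a shift of length $\pi a$. This shift is the composition of $\rho_{\pi/\ell}$ and $x\mapsto\bar x$. So a $\rho_t$-invariant function which changes sign under $x\mapsto\bar x$ is antiperiodic. On each $\alpha$-circle an antiperiodic function satisfies
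\begin{equation}\label{eq:anti}
\sup|f|\leq C\sup|D_\alpha f|,\qquad \int f^2\leq C\int|D_\alpha f|^2.
\end{equation}

\begin{lemma}\label{lem:helicoid}
The following hold.
\begin{enumerate}
\item $\mc H$ is a smooth hypersurface. In balls of a fixed radius centered on $\mc H$ it is a single graph, with $C^k$ bounds independent of $\ell$. An $\alpha$-circle either lies in $\mc H$, or is cut by $\mc H$ into arcs of length $\pi a$ on which $h$ has alternating signs.
\item Every $p\in\Gamma$ is fixed by some $j\in G\setminus G_+$ which acts as $-1$ on the normal plane of $\Gamma$ at $p$. In particular, continuous odd functions vanish on $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\mc H$ we have $|\nabla(\ell bh)|^2=1+\ell^2b^2|w|^2/a^2$. So on $B_1(x_0)$ the function $\ell bh/(1+\ell|w(x_0)|)$ has bounded derivatives of all orders, and its gradient is bounded below on its zero set. This gives the first assertions in (1), and the last one is clear from the formula for $h$.

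For (2), let $p$ have coordinates $\alpha_0,w_0$, so that $w_0\in i\mb Re^{i\ell\alpha_0}$. The element $j=\rho_{\alpha_0}\sigma\tau\rho_{-\alpha_0}$ acts by $(Y,\alpha,w)\mapsto(-Y,2\alpha_0-\alpha,-e^{2i\ell\alpha_0}\bar w)$. It fixes $p$ and reverses the signs of $Y$ and $h$.
\end{proof}

\subsection{A weighted energy estimate}
The next lemma is the standard estimate of Agmon \cite{Ag82}.

\begin{lemma}\label{lem:agmon}
Let $U$ be a bounded open subset of a Riemannian manifold and $V$ a bounded function. Suppose that
\[ Q(\zeta):=\int_U|\nabla\zeta|^2-V\zeta^2\geq\lambda^2\int_U\zeta^2\qquad\text{for all }\zeta\in H^1_0(U). \]
If $f\in H^1_0(U)$ solves $\Delta f+Vf=F$, and $\eta>0$ is Lipschitz with $|\nabla\eta|\leq\lambda\eta/2$, then
\[ \|\eta f\|_{L^2}\leq\tfrac43\lambda^{-2}\|\eta F\|_{L^2}. \]
\end{lemma}
\begin{proof}
Testing the equation with $\eta^2f$ gives $Q(\eta f)=-\int\eta^2fF+\int f^2|\nabla\eta|^2$. Hence $\frac34\lambda^2\|\eta f\|_{L^2}^2\leq\|\eta f\|_{L^2}\|\eta F\|_{L^2}$.
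\end{proof}

\subsection{Results from the literature}
Besides linear elliptic theory \cite{GT} and the basic theory of area-minimizing currents \cite{Si83}, we use the following results.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R:graph} \emph{Minimal graphs} \cite{JS68,Sp07}. On a compact manifold with nonnegative Ricci curvature and nonempty totally geodesic boundary, the Dirichlet problem for the minimal surface equation with smooth data has a unique smooth solution. The gradient of a solution at the center of a ball is bounded in terms of its supremum and the geometry of the ball.
\item\label{R:max} \emph{Maximum principle} \cite{SW89}. If the support of a stationary varifold of codimension one lies on one side of a connected smooth minimal hypersurface and touches it, then it contains that hypersurface.
\item\label{R:HS} \emph{Boundary regularity} \cite{HaS79}. Consider an area-minimizing current of codimension one in Euclidean space, whose boundary is a smooth submanifold with multiplicity one. Near a boundary point, either it is a smooth hypersurface with boundary and has multiplicity one, or its support continues smoothly across the boundary, with multiplicities $m\geq2$ and $m-1$ on the two sides.
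\item\label{R:Allard} \emph{Allard's theorems} \cite{Al72,Al75}. An area-minimizing current with smooth boundary is smooth near a boundary point at which a tangent cone is a half-hyperplane of multiplicity one. If area-minimizing currents, with smoothly converging metrics and boundaries, converge to a smooth hypersurface of multiplicity one, then the convergence is smooth up to the boundary. The same holds for minimal hypersurfaces without boundary which converge as varifolds.
\item\label{R:SS} \emph{Stable compactness} \cite{SS81}. A varifold limit of smooth, properly embedded, two-sided, stable minimal hypersurfaces with locally bounded area is a smooth embedded hypersurface outside a set of codimension at least seven.
\end{enumerate}

\section{The helicoidal Scherk tower}\label{sec:model}

In this section we work in $(\mb R^2\times N,g_0)$.

\begin{proposition}\label{prop:model}
There are constants $K\geq1$ and $\kappa,r_0>0$ such that, for every $\ell\geq2$, there is a domain $\Omega_S\subset\mb R^2\times N$ whose boundary $S=S_\ell$ is a smooth properly embedded minimal hypersurface with the following properties. All constants are independent of $\ell$.
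\begin{enumerate}
\item\label{m:sym} $G_+$ preserves $\Omega_S$. The maps $\sigma$ and $\sigma'$ preserve $S$ and exchange its two sides.
\item\label{m:shape} $S$ meets $\{Y=0\}$ transversally and exactly along $\Gamma$, and $\Omega_S\cap\{Y=0\}=\{Y=0,\ h>0\}$. In $\{Y\neq0\}$, $S$ is a smooth graph $X=u(Y,x)$ and $\Omega_S=\{Y(X-u)<0\}$. Moreover, $XYh\geq0$ on $S$.
\item\label{m:geom} In each ambient ball of radius $r_0$ centered on $S$, $S$ is a single graph with uniform $C^k$ bounds.
\item\label{m:middle} For $\delta>0$ we have $|u|+|Du|\leq C_\delta$ on $\{|Y|\geq\delta\}$. Given $K',\epsilon>0$, there is $\delta>0$ such that $S\cap\{|X|\leq K',|Y|\leq\delta\}$ lies within intrinsic distance $\epsilon$ of $\Gamma$.
\item\label{m:wings} In $\{|X|\geq K\}$, $S$ is a graph $Y=\tilde u(X,x)$. We have
\[ |D^ku|\leq C_ke^{-\kappa|Y|}\ \text{ for }|Y|\geq K,\qquad |D^k\tilde u|\leq C_ke^{-\kappa|X|}\ \text{ for }|X|\geq K, \]
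and on these sets both functions have $C^1$ norm at most $\frac1{10}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\emph{Step 1: Approximating graphs.} For $k\in\mb N$, let $u_k$ be the solution of the minimal surface equation on $[0,k]\times N$ with
\[ u_k(0,x)=kh(x),\qquad u_k(k,x)=0, \]
given by \ref{R:graph}. By uniqueness, $u_k$ is $G_+$-invariant and $u_k(Y,\bar x)=-u_k(Y,x)$. By Lemma \ref{lem:helicoid}(2) it vanishes where $h=0$. The maximum principle gives $0\leq u_k\leq u_{k+1}$ where $h\geq0$. So $Xh\geq0$ on the graph $X=u_k(Y,x)$.

The unit normal of the graph, extended independently of $X$, is divergence free on $\mb R\times[0,k]\times N$. The nearest point retraction onto this slab does not increase area. Hence the graph is locally area-minimizing in $\mb R^2\times N$, and its area in unit balls is uniformly bounded.

\medskip
\noindent\emph{Step 2: On the graph of $u_k$ we have $\min\{|X|,Y\}\leq C_0$, with $C_0$ independent of $k$ and $\ell$.}

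In this step we pass to the quotient by $\alpha\mapsto\alpha+2\pi/\ell$, so that the $\alpha$-circles have length $2\pi a$. Let $p$ be a point of the graph with $t_0:=\min\{|X(p)|,Y(p)\}>2$. Using $\sigma'$, we may assume $X(p)>0$. Let $W_t$ be the union of the $\alpha$-circles at distance less than $t$ from $p$, and put
\[ E=\{0<X<u_k(Y,x),\ 0<Y<k\},\qquad m(t)=\mathrm{Vol}(E\cap W_t). \]
Let $P(t)$ be the area of the graph in $W_t$.

For $t<t_0$, the boundary of $E\cap W_t$ consists of the graph and of $E\cap\partial W_t$. The divergence theorem for the extended normal gives $P(t)\leq m'(t)$ for almost every such $t$. On the other hand, $E\subset\{h>0\}$. So an $\alpha$-circle in $W_t$ which meets $E$ does so in length at most $\pi a$, and it also meets the graph. This gives $m(t)\leq\pi aP(t)$. Therefore $m\leq\pi a\,m'$.

By the monotonicity formula $P(1)\geq c$, and hence $m(2)\geq c$. It follows that
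\[ c\,e^{(t_0-2)/(\pi a)}\leq m(t_0)\leq\mathrm{Vol}(W_{t_0})\leq Ct_0^{n-1}, \]
which bounds $t_0$.

\medskip
\noindent\emph{Step 3: The limit and its ends.} Fix $\ell$ and let $k\to\infty$. The lower boundaries $\{Y=0,\ h=X/k\}$ converge to $\Gamma$ smoothly on compact sets. So the graphs converge subsequentially to a locally area-minimizing current $\mc T_\ell$ with boundary $\Gamma$, and
\begin{equation}\label{eq:support}
\spt\mc T_\ell\subset\{Y\geq0,\ Xh\geq0,\ \min\{|X|,Y\}\leq C_0\}.
\end{equation}
Near any point off $\Gamma$ the graphs are boundaries of sets. Hence so is $\mc T_\ell$, and it has multiplicity one there. The same applies to its tangent cones and to the limits below.

By a \emph{pointed limit} we mean a subsequential limit of $(\mb R^2\times N,\mc T_{\ell_i},p_i)$ for arbitrary $\ell_i\geq2$ and $p_i\in\spt\mc T_{\ell_i}$, where we translate in $X$ or in $Y$ if that coordinate of $p_i$ is unbounded. The factors $N$ converge to a manifold $N'$, which is $\mb R^{n-2}$ if $\ell_i\to\infty$. By Lemma \ref{lem:helicoid}(1), $\mc H$ converges smoothly to a hypersurface which divides $N'$ into two nonempty open sets $N'_\pm$, the limits of $\{\pm h>0\}$.

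We claim that
\begin{equation}\label{eq:flat}
\epsilon(t):=\sup_\ell\ \sup_{\spt\mc T_\ell\cap\{d\geq t\}}\min\{|X|,Y\}\longrightarrow0\qquad\text{as }t\to\infty.
\end{equation}
The function $\epsilon(t)$ is bounded and nonincreasing. Suppose that its limit $\epsilon_0$ is positive, and choose $p_i$ with $d(p_i)\to\infty$ along which $\min\{|X|,Y\}\to\epsilon_0$. We may assume $X(p_i)>0$. If $X(p_i)\to\infty$, the pointed limit lies in $\{Y\leq\epsilon_0\}$ and touches $\{Y=\epsilon_0\}$. If $Y(p_i)\to\infty$, it lies in $\{X\leq\epsilon_0\}$ and touches $\{X=\epsilon_0\}$. By \ref{R:max} it contains the whole hypersurface which it touches. In both cases this contradicts $Xh\geq0$ over $N'_-$. This proves \eqref{eq:flat}.

\medskip
\noindent\emph{Step 4: Regularity.} By \eqref{eq:flat}, $|X|\leq C_\delta$ on $\spt\mc T_\ell\cap\{Y\geq\delta\}$. The graphs converge to $\spt\mc T_\ell$ locally in the Hausdorff sense, and $u_k(Y,\cdot)$ has zeros on the connected manifold $N$. So on compact subsets of $\{Y\geq\delta\}$ we have $|u_k|\leq C_\delta+1$ for large $k$. By \ref{R:graph} and the monotonicity in $k$, $u_k$ converges smoothly on $\{Y>0\}$ to a function $u$ with the same symmetries. Its $C^k$ norms on $\{Y\geq\delta\}$ are bounded independently of $\ell$.

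Next, $\spt\mc T_\ell\cap\{Y=0\}=\Gamma$. Otherwise, by \ref{R:max}, the support would contain a component of $\{Y=0\}\setminus\Gamma$. Such a component is invariant under translation in $X$, which contradicts \eqref{eq:support}. At a point of $\Gamma$, a tangent cone has multiplicity one. By \ref{R:HS} it is a half-hyperplane. By \ref{R:Allard}, $\mc T_\ell$ is therefore a smooth hypersurface $S^+$ with boundary $\Gamma$. The function $Y$ is harmonic on $S^+$ and positive in its interior, so the Hopf lemma shows that $S^+$ is transversal to $\{Y=0\}$.

These arguments apply without change to pointed limits with $d(p_i)$ bounded. If $d(p_i)\to\infty$, then \eqref{eq:support}, \eqref{eq:flat} and the constancy theorem show that the limit is $\{X=0\}$ or the closure of one of the sets $\mb R\times\{0\}\times N'_\pm$, with multiplicity one. Thus every pointed limit is smooth, and by \ref{R:Allard} the convergence is smooth up to the boundary.

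\medskip
\noindent\emph{Step 5: Reflection.} Let $S=S^+\cup\sigma(S^+)$, and extend $u$ as an odd function of $Y$. Given $p\in\Gamma$, let $j$ be as in Lemma \ref{lem:helicoid}(2). Then $\sigma(S^+)=j(S^+)$, so the two halves have opposite conormals at $p$. Hence $S$ is a $C^{1,1}$ minimal hypersurface, and so it is smooth. Define $\Omega_S$ by the formulas in \eqref{m:shape}. Then \eqref{m:sym} and \eqref{m:shape} hold.

In the same way, the two halves of each pointed limit form a smooth embedded hypersurface of multiplicity one, to which $S_{\ell_i}$ converges smoothly. If $|X(p_i)|\to\infty$, the halves lie over $N'_+$ and $N'_-$ and form $\{Y=0\}$. If $d(p_i)$ is bounded, the limit meets $\{Y=0\}$ only along the limit of $\Gamma$. Arguing by contradiction, we obtain \eqref{m:geom} and \eqref{m:middle}. We also obtain \eqref{m:wings} for large $K$, except for the exponential rate.

\medskip
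\noindent\emph{Step 6: Exponential decay.} On $[K,\infty)\times N$ the function $u$ is antiperiodic, has $C^1$ norm at most $\frac1{10}$, and solves $\dv(Du/\sqrt{1+|Du|^2})=0$. Pass again to the quotient used in Step 2. Fix $q$ with $Y(q)\geq K+2$, and let $\eta=\zeta(Y)e^{-\kappa r}$. Here $r$ is the distance from the $\alpha$-circle through $q$, and $\zeta$ increases from $0$ to $1$ on $[K,K+1]$. By \eqref{eq:anti} and the equation tested with $\eta^2u$,
\[ \int\eta^2u^2\leq C\int\eta^2|Du|^2\leq C\int u^2|D\eta|^2\leq C\kappa^2\int\eta^2u^2+C\int_{\{K\leq Y\leq K+1\}}e^{-2\kappa r}. \]
For a small fixed $\kappa$ this gives $\int_{B_1(q)}u^2\leq Ce^{-\kappa Y(q)}$. Interior estimates give the bounds for $u$, after halving $\kappa$. By invariance under $G$, the function $\tilde u$ is also antiperiodic, and the same argument applies to it.
\end{proof}

\section{The initial hypersurface and its topology}\label{sec:initial}

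We fix two scales,
\[ \Lambda=(\log\ell)^2,\qquad R=\Lambda^8. \]
Every power of $R$ is $o(\ell)$, while $e^{-\kappa\Lambda}$ decays faster than every power of $1/\ell$.

We define a closed embedded hypersurface $\Sigma\subset\mb S^n$ as follows. In $\{d\leq\Lambda\}$ it coincides with $S$. For $|Y|\geq\Lambda$ it is the graph $X=\psi(Y/\Lambda)u$, and for $|X|\geq\Lambda$ it is the graph $Y=\psi(X/\Lambda)\tilde u$. Thus the part of $\Sigma$ where $d\geq2\Lambda$ is the union of
\[ \Sigma_\Cl=\Cl\cap\{|Y|\geq2\Lambda\}\qquad\text{and}\qquad\Sigma_\Eq=\Eq\cap\{|X|\geq2\Lambda\}. \]
The hypersurface $\Sigma$ is $G$-invariant, and it has the uniformly bounded geometry described in Proposition \ref{prop:model}\eqref{m:geom}. It bounds a domain $\Omega$ which agrees with $\Omega_S$ in $\{d\leq\Lambda\}$. The outer unit normal $\nu$ satisfies $\gamma_*\nu=\chi(\gamma)\nu$ for $\gamma\in G$, and $\nu=\sgn(Y)\partial_X$ on $\Sigma_\Cl$.

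The mean curvature $H_0$ of $\Sigma$ with respect to $g$ is odd. By \eqref{eq:metric} and Proposition \ref{prop:model},
\begin{equation}\label{eq:H0}
\spt H_0\subset\{d\leq2\Lambda\},\qquad |\nabla^kH_0|\leq C_k\Lambda/\ell.
\end{equation}

\begin{proposition}\label{prop:topology}
For large $\ell$, $\Sigma$ is smoothly isotopic to the equator.
\end{proposition}

\begin{proof}
We fix $\ell$; the small numbers $\varepsilon$ and $\delta$ below may depend on it. We work in the region $\{0<\theta<\frac\pi2\}$, with coordinates $(X,\alpha,\omega)$. Let $\overline\nabla$ be the gradient for the product of $dX^2$ and the metric of $\Cl$. This product metric agrees with $g_0$ along $\{Y=0\}$. The functions $\hat y=\sin s$ and $\hat h=h\cos s$ are smooth, and linear in $\omega$. Put $\eta=\psi(X/2K)$ and
\[ F=X\hat y-\varepsilon\eta\hat h=\langle\omega,\mathbf e\rangle,\qquad \mathbf e(X,\alpha)=(-\varepsilon\eta e^{i\ell\alpha},0,X)\in\mb C\times\mb R^{n-4}\times\mb R. \]
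The vector $\mathbf e$ never vanishes, so $\Sigma'=\{F=0\}$ is smooth. It coincides with $\Eq$ where $|X|\geq4K$, and we extend it by $\Eq$ to a closed hypersurface. Let $\Omega'=\{F<0\}$.

\medskip
\noindent\emph{Step 1: $\Sigma'$ is isotopic to $\Eq$.} The unit vector $\hat{\mathbf e}=\mathbf e/|\mathbf e|$ is a smooth function of $z_1$ on the closed unit disk. It equals $(0,0,1)$ near $z_1=0$ and $(0,0,-1)$ near $|z_1|=1$. With $\mathbf x=(z_2,v,y)$ we have
\[ \Sigma'=\{(z_1,\mathbf x)\in\mb S^n:\langle\mathbf x,\hat{\mathbf e}(z_1)\rangle=0\}. \]
Since the disk is contractible, there is a smooth map $O$ from the disk to $SO(n-1)$ with $O(0)=I$ and $\hat{\mathbf e}(z_1)=O(z_1)\hat{\mathbf e}(0)$. The diffeomorphisms $(z_1,\mathbf x)\mapsto(z_1,O(tz_1)\mathbf x)$, $t\in[0,1]$, carry $\Eq$ to $\Sigma'$.

\medskip
\noindent\emph{Step 2: A vector field transversal to both $\Sigma$ and $\Sigma'$.} Let
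\[ Z=\psi(X/K)\,\hat y\,\partial_X+\delta\,\overline\nabla F. \]
On the support of $\psi(X/K)$ we have $\partial_XF=\hat y$. Hence
\begin{equation}\label{eq:lyapunov}
ZF=\psi(X/K)\hat y^2+\delta|\overline\nabla F|^2.
\end{equation}
In particular $Z$ points out of $\Omega'$ along $\Sigma'$. We show that it points out of $\Omega$ along $\Sigma$, if first $\varepsilon$ and then $\delta$ are chosen small. By Proposition \ref{prop:model}\eqref{m:shape} and the definition of $\Sigma$, the field $\hat y\partial_X$ points strictly out of $\Omega$ on $\Sigma\cap\{|X|\leq2K,\ Y\neq0\}$. It vanishes where $Y=0$.

In $\{|X|\geq K\}$, $\Sigma$ is a graph $Y=U$ with $|U|,|DU|\leq\frac15$. Proposition \ref{prop:model}\eqref{m:shape} shows that $\Omega=\{X(Y-U)<0\}$ there. On this graph,
\[ \sgn(X)\,\big\langle\overline\nabla(X\hat y),\overline\nabla(Y-U)\big\rangle=\frac{|X|\cos s}{\ell b}-\sgn(X)\,\hat y\,\partial_XU\geq\frac{\cos s-\frac1{25}}{\ell b}>0. \]
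So for small $\varepsilon$ the field $\overline\nabla F$ points strictly outward there, and so does $Z$.

The set $\Sigma\cap\{|X|\leq K\}$ is compact. So it remains to check that $\overline\nabla F$ points strictly outward on $\Gamma\cap\{|X|\leq K\}$, and then to take $\delta$ small. On this set $\overline\nabla F=(\ell b)^{-1}X\partial_Y-\varepsilon\nabla h$. Let $(\nu_Y,\nu_h)$ be the components of the outer $g_0$-normal of $S$ in the normal plane of $\Gamma$, with respect to $\partial_Y$ and $\nabla h/|\nabla h|$. Let $(\mu_Y,\mu_h)$ be those of the inner conormal of $S\cap\{Y\geq0\}$. Proposition \ref{prop:model}\eqref{m:shape} gives $\nu_h<0$, $\mu_Y>0$ and $X\mu_h\geq0$. Since $\nu_Y\mu_Y+\nu_h\mu_h=0$, we get $X\nu_Y\geq0$. Hence $\overline\nabla F$ points strictly outward.

\medskip
\noindent\emph{Step 3: $\Sigma$ is isotopic to $\Sigma'$.} At a critical point of $F$ we have $\omega=\pm\hat{\mathbf e}$. If $|X|\geq2K$, this gives $|\hat y|\geq\frac12$, and so $\partial_XF\neq0$ for small $\varepsilon$. If $|X|\leq2K$, then $\hat y=\partial_XF=0$, which forces $X=0$ and $h=\pm1$. The points with $h=1$ lie in $\Omega\cap\Omega'$, and those with $h=-1$ lie outside the closures of both domains.

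Thus the closure $\mc K$ of the symmetric difference of $\Omega$ and $\Omega'$ contains no critical point of $F$. It is compact, because the two domains agree where $|X|\geq2\Lambda$. By \eqref{eq:lyapunov}, no half-orbit of $Z$ stays in $\mc K$.

By Step 2, each orbit meets each of $\Sigma$ and $\Sigma'$ at most once. An orbit which meets one of them at a point not on the other enters $\mc K$ in forward or in backward time, and it can leave $\mc K$ only by crossing the other. So the orbit through $p\in\Sigma$ meets $\Sigma'$ at a unique time $t(p)$, and this defines a bijection from $\Sigma$ to $\Sigma'$. By transversality $t(p)$ is smooth, and it vanishes where $|X|\geq2\Lambda$. Flowing $p$ for time $\lambda t(p)$, $\lambda\in[0,1]$, gives the isotopy.
\end{proof}

\section{The linearized problem}\label{sec:linear}

\subsection{The mean curvature map}
For odd functions on $\Sigma$, or on $S$, define
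\[ \|F\|_0=\sup_p\varrho(p)\|F\|_{C^{0,1/2}(B_1(p))},\qquad \|f\|_2=\sup_p\varrho(p)\|f\|_{C^{2,1/2}(B_1(p))}. \]
For even functions on $\Cl$, define
\[ \|\varphi\|_*=\sup_p\Big(\ell^{-1}|\varphi(p)|+|\nabla\varphi(p)|+\varrho(p)\|\nabla^2\varphi\|_{C^{0,1/2}(B_1(p))}\Big). \]
Let $\ms Y$ be the Banach space of odd $C^{0,1/2}$ functions on $\Sigma$, with the norm $\|\cdot\|_0$. Let $\ms X$ be the space of pairs $(\varphi,f)$ of class $C^{2,1/2}$, with $\varphi$ even on $\Cl$ and $f$ odd on $\Sigma$, with the norm $\|\varphi\|_*+\|f\|_2$. We extend $\varphi$ to $\{0<\theta<\frac\pi2\}$ independently of $\theta$.

Fix $\beta\in C_c^\infty((0,\frac\pi2))$, independent of $\ell$ and equal to $1$ near $\theta_0$. Let $\Phi_t$ be the flow of $\beta(\theta)\partial_X$. It commutes with $G$ and preserves $\Eq$. For small $(\varphi,f)\in\ms X$ consider the $G$-equivariant immersion
\begin{equation}\label{eq:iota}
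\iota_{\varphi,f}:\Sigma\to\mb S^n,\qquad\iota_{\varphi,f}(p)=\Phi_{\varphi(p)}\big(\exp_p(f(p)\nu(p))\big).
\end{equation}
Near $\theta=0$ and $\theta=\frac\pi2$ the flow is trivial, so the value of $\varphi$ is irrelevant there. Let $\ms H(\varphi,f)\in\ms Y$ be the mean curvature of $\iota_{\varphi,f}$. Then $\ms H(0,0)=H_0$, and the derivative of $\ms H$ at the origin is
\[ \ms L(\varphi,f)=\ms M\varphi-Lf. \]
Here $L$ is the Jacobi operator of $\Sigma$ in the metric $g$, and $\ms M\varphi$ is the derivative of the mean curvature under the variation $\varphi\beta\partial_X$. Writing $L_\Cl$ and $L_\Eq$ for the Jacobi operators of $\Cl$ and $\Eq$, we have
\begin{equation}\label{eq:Mwings}
\ms M\varphi=-\sgn(Y)L_\Cl\varphi\ \text{ on }\Sigma_\Cl,\qquad\ms M\varphi=0\ \text{ on }\Sigma_\Eq.
\end{equation}
The goal of this section is the following result.

\begin{proposition}\label{prop:inverse}
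For large $\ell$ there is a linear map $\ms P:\ms Y\to\ms X$ with $\ms L\ms P=\mathrm{Id}$ and $\|\ms P\|\leq CR^{n+2}$.
\end{proposition}

We identify $S_R:=S\cap\{d<R\}$ with $\Sigma\cap\{d<R\}$, using the graph parametrizations where $d\geq\Lambda$. Let $L_0$ be the Jacobi operator of $S$ in the metric $g_0$. By \eqref{eq:metric}, the coefficients of $L-L_0$ are $O(R/\ell)$ in every $C^k$ norm.

\subsection{The inner problem}

\begin{lemma}\label{lem:coercive}
Let $U=S_R\cap\{Y>0\}$, and let $V$ be the potential of $L_0$. Then, for large $\ell$,
\[ Q(\zeta):=\int_U|\nabla\zeta|^2-V\zeta^2\geq cR^{-2}\int_U\zeta^2\qquad\text{for all }\zeta\in H^1_0(U). \]
\end{lemma}
\begin{proof}
We may assume $\zeta\in C_c^\infty(U)$. The $X$-component $\nu_X$ of the normal of $S$ is a Jacobi field, and it is positive on $U$. Hence
\[ Q(\zeta)=\int_U\nu_X^2|\nabla(\zeta/\nu_X)|^2. \]
Fix $\delta>0$. By Proposition \ref{prop:model}\eqref{m:middle}, for large $\ell$ the set $U\cap\{Y\geq\delta\}$ is a graph over $[\delta,R)\times N$ with bounded gradient, and $\nu_X\geq c_\delta$ on it. The function $\zeta/\nu_X$ vanishes near $Y=R$. The Poincar\'e inequality along the $Y$-lines gives
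\begin{equation}\label{eq:top}
\int_{U\cap\{Y\geq\delta\}}\zeta^2\leq C_\delta R^2Q(\zeta).
\end{equation}

For $K'\geq K$, the set $U\cap\{|X|\geq K'\}$ is a graph over a subset of $\{Xh>0\}$. It is a union of $\alpha$-arcs at whose ends $\zeta$ vanishes. So, with $C_1$ independent of $K'$,
\begin{equation}\label{eq:wing}
\int_{U\cap\{|X|\geq K'\}}\zeta^2\leq C_1\int_U|\nabla\zeta|^2.
\end{equation}
On this set $|V|\leq Ce^{-\kappa K'}$, and we fix $K'$ so that $|V|\leq1/(4C_1)$ there.

By Proposition \ref{prop:model}\eqref{m:middle}, $U\cap\{|X|\leq K',Y\leq\delta\}$ lies in a collar of $\Gamma$ whose width $\epsilon$ tends to zero with $\delta$. Since $\zeta$ vanishes on $\Gamma$,
\begin{equation}\label{eq:collar}
\int_{U\cap\{|X|\leq K',\,Y\leq\delta\}}\zeta^2\leq C\epsilon^2\int_U|\nabla\zeta|^2.
\end{equation}
We fix $\delta$ so that $C\epsilon^2\sup|V|\leq\frac14$. Both $K'$ and $\delta$ are independent of $\ell$. The three inequalities give
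\[ \int_UV\zeta^2\leq\frac12\int_U|\nabla\zeta|^2+CR^2Q(\zeta), \]
and so $\int_U|\nabla\zeta|^2\leq CR^2Q(\zeta)$. Adding \eqref{eq:top}, \eqref{eq:wing} and \eqref{eq:collar} now proves the lemma.
\end{proof}

\begin{lemma}\label{lem:inner}
Let $F$ be an odd function on $S$, supported in $\{d\leq R/8\}$, with $\|F\|_0\leq1$. There is a unique odd $f\in H^1_0(S_R)$ with $L_0f=F$. It satisfies:
\begin{enumerate}
\item $\|f\|_{C^{2,1/2}(B_1(p))}\leq CR^{(n+2)/2}$ if $d(p)\leq3R/4$;
\item $|\nabla^kf|\leq C_kR^{3/2-k}$ on $\{R/5\leq d\leq3R/5\}$;
\item if $F\circ\sigma'=-F$, then $|\nabla^kf|\leq C_kR^{-10}$ on $\{R/5\leq d\leq3R/5\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:helicoid}(2), odd functions in $H^1_0(S_R)$ restrict to elements of $H^1_0(U)$. Also $S_R\setminus\Gamma=U\cup\sigma(U)$. So Lemma \ref{lem:coercive} and the Lax--Milgram theorem give a unique odd $f$ which solves the equation against odd test functions. Averaging a test function over $G$ with the weight $\chi$ shows that $f$ solves it against all test functions.

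Fix $x_0\in N$, and apply Lemma \ref{lem:agmon} on $U$ with $\lambda=c/R$ and $\eta=\exp(-\frac\lambda2\dist_N(x,x_0))$. The part of $S\cap\{i\leq d\leq i+1\}$ which lies over a unit ball of $N$ has bounded area. Since $\dim N=n-2$,
\[ \int\eta^2F^2\leq C\sum_{i\geq0}(1+i)^{-2}\int_N\eta^2\leq CR^{n-2}. \]
Hence the integral of $f^2$ over the part of $S_R$ lying over $B_R(x_0)$ is at most $CR^{n+2}$. The Schauder estimates give (1).

On $\{R/8<d<R\}$ we have $L_0f=0$. In the graph parametrizations, $L_0$ differs there from the Laplacian of $\mb R\times N$ by $O(e^{-\kappa R/8})$. Balls of radius $R$ in $\mb R\times N$ are almost Euclidean, because $R=o(\ell)$. Interior estimates on balls of radius $R/20$ give
\[ |\nabla^kf|\leq C_kR^{-k}\big(R^{-(n-1)}R^{n+2}\big)^{1/2}, \]
which is (2).

In case (3), uniqueness gives $f\circ\sigma'=-f$. On the graphs $X=u$ the map $\sigma'$ acts by $x\mapsto\bar x$, and on the graphs $Y=\tilde u$ the map $\sigma$ does so. Thus $f$ is antiperiodic on $\{K\leq d<R\}$, and so are its derivatives in the product $\mb R\times N$. Applying \eqref{eq:anti} twelve times and using (2), we obtain (3).
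\end{proof}

\subsection{The outer problems}

\begin{lemma}\label{lem:outer}
Let $F$ be a function on $\Eq$ or on $\Cl$ which vanishes on $\{d\leq R/16\}$ and satisfies $\|F\|_{C^{0,1/2}(B_1(p))}\leq B/(R+\varrho(p))$ for all $p$.
\begin{enumerate}
\item If $F$ is an odd function on $\Eq$, there is a unique odd solution of $L_\Eq f=F$, and
\[ \|f\|_{C^{2,1/2}(B_1(p))}\leq CB/(R+\varrho(p)). \]
\item If $F$ is an even function on $\Cl$, there is a unique even solution of $L_\Cl\varphi=F$, and
\begin{equation}\label{eq:phi}
\|\varphi\|_*\leq C\Lambda B,\qquad|\nabla^k\varphi|\leq C_k\Lambda B/R\ \text{ on }\{|Y|\leq R/32\}\text{ for }k\geq2.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The function $q=\re(z_1^\ell\bar z_2)$ is an eigenfunction of $-\Delta$ on $\Eq$, with eigenvalue $(\ell+1)(\ell+n-1)/\ell^2\geq1$. It is positive on $U=\{q>0\}$, and $L_\Eq=\Delta+(n-1)/\ell^2$. So for large $\ell$ the hypothesis of Lemma \ref{lem:agmon} holds on $U$ with $\lambda=\frac12$. Odd functions vanish on $\{q=0\}$ by Lemma \ref{lem:helicoid}(2) and continuity. Existence and uniqueness follow as in Lemma \ref{lem:inner}.

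Apply Lemma \ref{lem:agmon} with $\eta=e^{-\dist(\cdot,p)/4}$, and use
\[ R+\varrho(p)\leq(R+\varrho(p'))(1+\dist(p,p')). \]
Since $\sigma(U)=\{q<0\}$, this gives $\|f\|_{L^2(B_2(p))}\leq CB/(R+\varrho(p))$. The Schauder estimates finish the proof.

(2) We have $L_\Cl=\Delta+2(n-1)/\ell^2$. The eigenvalues of $-\Delta$ on $\Cl$ are
\[ \frac{n-1}{\ell^2}\Big(j^2+\frac{k(k+n-3)}{n-2}\Big),\qquad j,k\geq0, \]
where $j$ is the frequency in $\alpha$ and $k$ is the degree in $\omega$. The bracket equals $2$ only if $j=k=1$. Even functions are invariant under $\alpha\mapsto\alpha+2\pi/\ell$, so they are orthogonal to the kernel. Hence $\varphi$ exists and is unique, and $\varphi(p)=\int\mc G(p,\cdot)F$. Here $\mc G$ is the Green kernel on the orthogonal complement of the kernel of $L_\Cl$. Since $\dim\Cl=n-1\geq3$, it satisfies
\[ |\nabla_p^k\mc G(p,p')|\leq C_k\dist(p,p')^{3-n-k}. \]
These bounds are scale invariant, so the constants do not depend on $\ell$.

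For $1\leq t\leq C\ell$ we have
\begin{equation}\label{eq:average}
\int_{B_t(p)}\frac1{R+\varrho}\leq\frac{Ct^{n-1}\log\ell}{R+\varrho(p)+t}.
\end{equation}
This is clear if $t\leq(R+\varrho(p))/4$. Otherwise it follows by integrating in $Y$, because each level set of $Y$ has area at most $Ct^{n-2}$ in $B_t(p)$.

Split $F$ into a part supported in $B_3(p)$ and a part which vanishes on $B_2(p)$. The first part contributes at most $CB/(R+\varrho(p))$ to the $C^{2,1/2}(B_1(p))$ norm of $\varphi$, and it is zero if $|Y(p)|\leq R/32$. By \eqref{eq:average}, the second part contributes to $|\nabla^k\varphi|$ on $B_1(p)$ at most
\[ C_kB\log\ell\sum_t\frac{t^{2-k}}{R+\varrho(p)+t}, \]
where $t$ runs over the powers of $2$ in $[1,C\ell]$. This is at most $CB\ell\log\ell$ for $k=0$, at most $CB\Lambda$ for $k=1$, and at most $C_kB\Lambda/(R+\varrho(p))$ for $k\geq2$.
\end{proof}

\subsection{Moving the tower}
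The displacement $\varphi$ shears the tower, and it moves it to a place where the ambient metric has different proportions. Neither effect is small enough to be ignored. The next lemma corrects both.

\begin{lemma}\label{lem:move}
Let $\varphi$ be as in Lemma \ref{lem:outer}(2). Let $\hat F$ be the function on $\Sigma$ which equals $-\sgn(Y)L_\Cl\varphi$ on $\Sigma_\Cl$ and vanishes elsewhere. There is an odd function $f_\varphi$ on $\Sigma$, depending linearly on $\varphi$, such that
\[ \|f_\varphi\|_2\leq CR^{n+1}B,\qquad\|\ms L(\varphi,f_\varphi)-\hat F\|_0\leq C\Lambda^3B/R. \]
\end{lemma}
\begin{proof}
For functions, $O(\cdot)$ refers in this proof to the $C^{0,1/2}$ norm on unit balls.

Let $e$ be the derivative at $t=0$ of the mean curvature of $S$ in the metric $g_0+tk_1$, where $k_1$ is the tensor in \eqref{eq:metric}. These metrics are invariant under $G$ and $\sigma'$. So $e$ is odd and $e\circ\sigma'=-e$. The hypersurfaces $\{X=0\}$ and $\{Y=0\}$ are totally geodesic in all these metrics. By Proposition \ref{prop:model}, $|\nabla^ke|\leq C_ke^{-\kappa d}$.

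\medskip
\noindent\emph{Step 1: Bending.} Let $\nabla^0$ be the connection of $g_0$, and define the odd function
\[ f_b=-\psi_{3\Lambda}\;g(X\nabla^0\varphi,\nu). \]
By \eqref{eq:phi}, $\|f_b\|_2\leq C\Lambda^3B$. We claim that
\begin{equation}\label{eq:bend}
\ms M\varphi-Lf_b=\frac\varphi\ell\,e+O(\Lambda^2B/R)\qquad\text{on }\{d\leq6\Lambda\}.
\end{equation}

On $\{d\leq3\Lambda\}$ consider the ambient vector field $Z=\varphi\partial_X-X\nabla^0\varphi$. Along $\Sigma$, the variation field $\varphi\partial_X+f_b\nu$ differs from $Z$ by the tangential part of $X\nabla^0\varphi$. By \eqref{eq:H0}, this difference contributes $O(\Lambda^3B/\ell)$. The variation of the mean curvature under $Z$ equals the variation of the mean curvature of the fixed hypersurface $\Sigma$ when the metric varies by the Lie derivative $\mc L_Zg$. The one-form $g_0$-dual to $Z$ is $\varphi\,dX-X\,d\varphi$, and so
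\[ \mc L_Zg_0=-2X(\nabla^0)^2\varphi. \]
By \eqref{eq:phi} we have $|\varphi|\leq C\ell\Lambda B$, and $\nabla^0Z=O(\Lambda B)$ in $C^2$. Together with \eqref{eq:metric} this gives, in $C^2$,
\[ \mc L_Zg=\frac\varphi\ell\,k_1-2X(\nabla^0)^2\varphi+O(\Lambda^2B/\ell)=\frac\varphi\ell\,k_1+O(\Lambda^2B/R). \]
The variation of the mean curvature is a first order linear operator in the variation of the metric, with bounded coefficients. These coefficients differ by $O(\Lambda/\ell)$ from those for $(S,g_0)$. Since $\nabla(\varphi/\ell)=O(\Lambda B/\ell)$, we obtain \eqref{eq:bend} on $\{d\leq3\Lambda\}$.

On $\{2\Lambda\leq d\leq6\Lambda\}$ we have $\ms M\varphi=0$ by \eqref{eq:Mwings}, and $(\varphi/\ell)e=O(B/\ell)$. On $\Sigma_\Cl$ we have $X=0$, so $f_b=0$. On $\Sigma_\Eq$,
\[ f_b=-\psi_{3\Lambda}\,|X|\,\frac{\sin\theta}b\;\partial_Y\varphi|_{Y=0}. \]
As $\varphi$ is even, $\partial_Y\varphi|_{Y=0}$ is antiperiodic. By \eqref{eq:anti} and \eqref{eq:phi}, it is bounded by $C\Lambda B/R$ in $C^3$. So $Lf_b=O(\Lambda^2B/R)$ there, and \eqref{eq:bend} is proved.

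On $\{d\geq6\Lambda\}$ we have $f_b=0$ and $\ms M\varphi=\hat F$, while $\hat F=0$ on $\{d\leq6\Lambda\}$. Using the decay of $e$ once more, we conclude that
\begin{equation}\label{eq:bend2}
\Big\|\ms L(\varphi,f_b)-\hat F-\frac\varphi\ell\,\psi_{R/16}\,e\Big\|_0\leq C\Lambda^3B/R.
\end{equation}

\medskip
\noindent\emph{Step 2: Change of proportions.} Let $f_e$ be the solution of $L_0f_e=\psi_{R/16}e$ given by Lemma \ref{lem:inner}. Part (3) of that lemma applies to it. Put
\[ f_c=\frac\varphi\ell\,\psi_{R/4}f_e. \]
This function is odd, and $\|f_c\|_2\leq CR^{n+1}B$. Every derivative which falls on $\varphi/\ell$ gives a factor $O(\Lambda B/\ell)$, and $L-L_0=O(R/\ell)$. Therefore
\[ Lf_c=\frac\varphi\ell\,\psi_{R/16}\,e+\frac\varphi\ell\,[L_0,\psi_{R/4}]f_e+O(R^{n+2}B/\ell), \]
and all terms are supported in $\{d\leq R/2\}$. By Lemma \ref{lem:inner}(3), the commutator term is $O(\Lambda BR^{-10})$. Together with \eqref{eq:bend2}, this proves the lemma with $f_\varphi=f_b+f_c$.
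\end{proof}

\subsection{Proof of Proposition \ref{prop:inverse}}
Let $F\in\ms Y$ with $\|F\|_0=1$. Every construction below is linear in $F$.

Solve $L_0f_0=-\psi_{R/16}F$ by Lemma \ref{lem:inner}, and put $f_1=\psi_{R/4}f_0$. Then $\|f_1\|_2\leq CR^{n}$ and $\|(L-L_0)f_1\|_0\leq CR^{n+1}/\ell$. The function
\[ F':=F+L_0f_1=(1-\psi_{R/16})F+[L_0,\psi_{R/4}]f_0 \]
is odd and vanishes on $\{d\leq R/16\}$. By Lemma \ref{lem:inner}(2), the commutator is $O(R^{-1/2})$. It is supported in $\{R/4\leq d\leq R/2\}$, so
\[ \|F'\|_{C^{0,1/2}(B_1(p))}\leq\frac B{R+\varrho(p)}\qquad\text{with }B=CR^{1/2}. \]
Write $F'=F'_\Eq+F'_\Cl$, with the two parts supported in $\Sigma_\Eq$ and $\Sigma_\Cl$, and extend them by zero to $\Eq$ and $\Cl$.

Solve $L_\Eq f_\Eq=-F'_\Eq$ by Lemma \ref{lem:outer}(1). Put $f_2=(1-\psi(X/2\Lambda))f_\Eq$ on $\Sigma_\Eq$, and $f_2=0$ on the rest of $\Sigma$. Then $\|f_2\|_2\leq CB$. The cutoff produces an error only where $d\leq4\Lambda$, so
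\[ \|-Lf_2-F'_\Eq\|_0\leq C\Lambda B/R. \]
The function $\sgn(Y)F'_\Cl$ is even. Solve $L_\Cl\varphi=-\sgn(Y)F'_\Cl$ by Lemma \ref{lem:outer}(2). Then $\hat F=F'_\Cl$ in Lemma \ref{lem:move}.

Define $\ms P_0F=(\varphi,f_1+f_2+f_\varphi)$. We have $\|\ms P_0\|\leq CR^{n+2}$. Since $R=\Lambda^8$,
\[ \|\ms L\ms P_0F-F\|_0\leq C\Lambda^3R^{-1/2}+CR^{n+1}/\ell\leq C/\Lambda. \]
For large $\ell$ the right side is less than $\frac12$, and we take $\ms P=\ms P_0(\ms L\ms P_0)^{-1}$. \qed

\section{Existence of minimal hyperspheres}\label{sec:proof}

\subsection{The quadratic remainder}
Write $\ms H=H_0+\ms L+\ms Q$.

\begin{lemma}\label{lem:quadratic}
If $\mathbf u_1,\mathbf u_2\in\ms X$ have norm at most a small constant $c$, then
\[ \|\ms Q(\mathbf u_1)-\ms Q(\mathbf u_2)\|_0\leq C\Lambda\big(\|\mathbf u_1\|+\|\mathbf u_2\|\big)\|\mathbf u_1-\mathbf u_2\|. \]
\end{lemma}
\begin{proof}
Regard $\varphi$ as a function on the part of $\Sigma$ lying in a fixed neighborhood of $\spt\beta$. Let $J=(\varphi/\ell,\nabla\varphi,\nabla^2\varphi)$ and $J'=(f,\nabla f,\nabla^2f)$. On unit balls, the $C^{0,1/2}$ norm of $J$ is at most $C\|\varphi\|_*$, and that of $J'$ is at most $C\|f\|_2/\varrho$. We claim that
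\[ \ms H(\varphi,f)(p)=\mathfrak h(p;J(p),J'(p)), \]
where $\mathfrak h$ is smooth for $|J|+|J'|\leq c$, with derivatives of all orders bounded independently of $\ell$.

To compute the mean curvature at $p_0$, apply the diffeomorphism $\Phi_{-\varphi(p_0)}$. The immersion becomes $p\mapsto\Phi_{\varphi(p)-\varphi(p_0)}(\exp_p(f\nu))$. Its $2$-jet at $p_0$ is a uniformly smooth function of $\nabla\varphi$, $\nabla^2\varphi$ and $J'$. The metric becomes $\Phi_{\varphi(p_0)}^*g$. It is a uniformly smooth function of $\varphi(p_0)/\ell$, because $\Phi_{\ell t}$ is the flow of the fixed vector field $\beta\partial_\theta$. This proves the claim.

Taylor's formula now gives the required estimate without the weight $\varrho$. On $\{d\leq3\Lambda\}$ the weight costs a factor $C\Lambda$.

On $\Sigma_\Eq$ we have $\mathfrak h(p;J,0)=0$ for every $J$, because $\Phi_t$ preserves $\Eq$. So $\mathfrak h=\mathfrak h_1(p;J,J')J'$ with $\mathfrak h_1$ uniformly smooth, and
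\[ \ms Q=\big(\mathfrak h_1(p;J,J')-\mathfrak h_1(p;0,0)\big)J'. \]
The factor $J'$ supplies the weight.

On $\Sigma_\Cl$, the image of $\iota_{\varphi,f}$ is the graph $X=U:=\varphi+\sgn(Y)f$ over $\Cl$. By scaling, its mean curvature has the form
\[ a^{ij}(U/\ell,\nabla U)\nabla_{ij}U+\ell^{-1}a_0(U/\ell,\nabla U), \]
where $a^{ij}$ and $a_0$ are smooth and independent of $\ell$. Here the weight is supplied by $\nabla^2U$ in the first term, and by $\ell^{-1}\leq C/\varrho$ in the second.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

\noindent\emph{Step 1: Solving the equation.} By \eqref{eq:H0}, $\|H_0\|_0\leq C_2\Lambda^2/\ell$ for some constant $C_2$. Consider the map
\[ F\longmapsto-H_0-\ms Q(\ms PF) \]
on the ball $\{\|F\|_0\leq2C_2\Lambda^2/\ell\}$ of $\ms Y$. By Proposition \ref{prop:inverse} and Lemma \ref{lem:quadratic}, its Lipschitz constant is at most $C\Lambda^3R^{2n+4}/\ell$, which tends to zero. So for large $\ell$ it is a contraction of this ball. If $F$ is its fixed point, then $(\varphi,f)=\ms PF$ satisfies
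\begin{equation}\label{eq:solution}
\ms H(\varphi,f)=0,\qquad\|\varphi\|_*+\|f\|_2\leq CR^{n+3}/\ell\longrightarrow0.
\end{equation}
Let $\iota=\iota_{\varphi,f}$ and $M_\ell=\iota(\Sigma)$. This is a $G$-invariant minimal hypersurface, and it is smooth by elliptic regularity. In particular, (2) holds.

\medskip
\noindent\emph{Step 2: Embeddedness and topology.} Define $\Psi(q)=\Phi_{\varphi(q)}(q)$. The function $\varphi$ is constant along the orbits of $\Phi$. So $\Psi$ is a diffeomorphism of $\mb S^n$, and replacing $\varphi$ by $t\varphi$ gives an isotopy to the identity. By \eqref{eq:solution}, $\Psi^*g-g$ tends to zero in $C^{1,1/2}$, uniformly on unit balls. With $q=\exp_p(f\nu)$ we have
\[ \Psi^{-1}(\iota(p))=\Phi_{\varphi(p)-\varphi(q)}(q). \]
By \eqref{eq:solution}, the $C^2$ distance between this map and the inclusion of $\Sigma$ tends to zero. Since $\Sigma$ has uniformly bounded geometry and a tubular neighborhood of uniform size, $\Psi^{-1}\circ\iota$ is an embedding isotopic to the inclusion. Proposition \ref{prop:topology} now gives (1).

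\medskip
\noindent\emph{Step 3: The limit.} In the unit sphere, $\Sigma$ agrees with $\Eq\cup\Cl$ except for pieces of volume $O(\Lambda/\ell)$. By \eqref{eq:solution}, the $C^1$ distance in the unit sphere between $\iota$ and the inclusion tends to zero. So $M_\ell$ converges to $\Eq\cup\Cl$ as a varifold with multiplicity one. By \ref{R:Allard} the convergence is smooth away from $\Eq\cap\Cl$. This is (3).

\medskip
\noindent\emph{Step 4: The Morse index.} We claim that there is $t_0>0$ such that, for all large $\ell$ and all $p\in\Gamma\cap\{X=0\}$, $M_\ell$ is unstable in the ambient $g$-ball of radius $t_0$ about $\iota(p)$.

Suppose not. Then there are $\ell_i\to\infty$ and points $p_i$ such that $M_{\ell_i}$ is stable in the ball of radius $i$ about $\iota(p_i)$. By Step 2 and Proposition \ref{prop:model}\eqref{m:geom}, $(M_{\ell_i},\iota(p_i))$ and $(S_{\ell_i},p_i)$ have the same subsequential limit $S'\subset\mb R^2\times\mb R^{n-2}$. It is a smooth, properly embedded, two-sided, stable minimal hypersurface. By Proposition \ref{prop:model}\eqref{m:geom} and \eqref{m:wings}, the rescalings $t^{-1}S'$ have locally bounded area and converge to $\{X=0\}\cup\{Y=0\}$ as $t\to\infty$. This contradicts \ref{R:SS}, and the claim follows.

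By Lemma \ref{lem:helicoid}(1), every point of $N$ is within distance $\pi a$ of $\mc H$. Also $N$ has volume $c\ell^{n-2}$. So we can choose at least $c\ell^{n-2}$ such points $p$ for which the balls are pairwise disjoint. This proves (4). \qed

\subsection{Proof of Theorem \ref{thm:A}}
By Theorem \ref{thm:B}(1), each $M_\ell$ is an embedded minimal hypersphere. Congruent hypersurfaces have the same Morse index. By Theorem \ref{thm:B}(4), each congruence class therefore contains only finitely many of the $M_\ell$. \qed

\end{document}
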